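\documentclass[12pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}
\def\QQ{{\mathbf Q}}
\def\ZZ{{\mathbf Z}}
\def\AA{{\mathbf A}}
\def\cO{{\mathcal O}}
\def\cM{{\mathcal M}}
\def\cT{{\mathcal T}}
\def\RV{{\rm RV}}
\def\rv{{\rm rv}}
\def\acl{{\rm acl}}
\def\Reg{{\rm Reg}}
\def\dist{{\rm dist}}

\begin{document}

\title[Lipschitz stratifications of definable sets]{Lipschitz stratifications of $p$-adic and Hensel minimal definable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that closed semi-algebraic and subanalytic sets over a $p$-adic field have Lipschitz stratifications in the sense of Mostowski: Lipschitz vector fields tangent to the strata extend from each skeleton to the whole set, with control on the constant. More generally, we construct Lipschitz stratifications in every $1$-h-minimal valued field of characteristic zero, whatever its residue characteristic, uniformly in families and in the field. For varieties over a number field, one algebraic stratification of the ambient space serves at all finite places, with constant $1$ at almost all of them. The proof extends to configurations of several points, and to all scales, the argument by which Cluckers, Comte and Loeser derived Verdier's condition from the Jacobian property.
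\end{abstract}

\maketitle

\section*{Introduction}

The subject of this paper is the existence of Lipschitz stratifications over valued fields, with the $p$-adic numbers as the main example.

We begin with the archimedean theory. Whitney \cite{Whitney} stratified analytic varieties in such a way that the limits of tangent spaces to a stratum contain the tangent spaces to the adjacent smaller strata. Verdier \cite{Verdier} made this quantitative: his condition $(w)$ bounds the angle between the tangent spaces at a point $x$ of the small stratum and a point $y$ of the large one by a multiple of $|x-y|$. In 1985 Mostowski \cite{Mostowski} introduced a much stronger condition and proved that complex analytic sets can be stratified so as to satisfy it. It consists of inequalities for products of orthogonal projections onto tangent spaces, along chains of points on strata of decreasing dimension. Parusi\'nski \cite{Par88} showed that these inequalities amount to an extension property for Lipschitz vector fields tangent to the strata, and he proved the existence of Lipschitz stratifications for semi-analytic and then for subanalytic sets \cite{Par88,Par94}. The polynomially bounded o-minimal case is due to Nguyen and Valette \cite{NV} and to Halupczok and Yin \cite{HY}. The latter authors translated Mostowski's conditions into valuative inequalities in a real closed valued field. Cubides Kovacsics and Halupczok \cite{CKH} then obtained stratifications satisfying these inequalities over algebraically closed valued fields of residue characteristic zero with analytic structure.

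Over a finite extension of $\QQ_p$, Cluckers, Comte and Loeser \cite{CCL} proved that semi-algebraic and subanalytic sets have stratifications satisfying $(w)$ and its relative version $(w_f)$. Forey \cite{Forey} extended this to other henselian fields. In residue characteristic zero one also has the t-stratifications of Halupczok \cite{Hal}, which exist in all Hensel minimal fields \cite{CHR}. They control tangent directions on large balls, but only modulo the maximal ideal. To our knowledge, the existence of Lipschitz stratifications has remained open over $\QQ_p$, and in general over valued fields that are neither algebraically closed nor real closed. We prove it here.

A first issue is that there are no canonical orthogonal projections over $\QQ_p$. It turns out that the ultrametric inequality allows a simple substitute for Mostowski's inequalities. Let $S_0\subset\dots\subset S_n$ be the skeleta of a stratification, let $T_y$ be the tangent space at $y$ to the stratum of $y$, and let $\delta(V,W)$ measure how far a subspace $V$ is from being contained in $W$. Over a $p$-adic field our condition says that, for every $d$ and every point $x\notin S_{d-1}$, there is a subspace $V$ of dimension $d$ such that
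\[
\delta(V,T_y)\le C\,\frac{|x-y|}{\dist(x,S_{d-1})}\qquad\text{for all }y.
\]
For $x$ in $S_d$ this is Verdier's condition with a constant of the best possible order. What makes it stronger is that $x$ may lie on any higher stratum; see the example in \ref{example}. The condition implies the valuative inequalities of \cite{HY} and \cite{CKH} (Proposition \ref{chains}), and over a local field it is equivalent to Parusi\'nski's extension property (Theorem \ref{extension}).

The main results are Theorem \ref{main}, which gives such stratifications in all $1$-h-minimal fields of characteristic zero, Theorem \ref{padic}, which is the $p$-adic form of the theorems of Mostowski and Parusi\'nski, and Theorem \ref{algebraic}, which treats algebraic varieties at all finite places at once. Lipschitz vector fields over $\QQ_p$ cannot be integrated as they are over the reals, and we state no isotopy theorem.

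The method comes from section 4 of \cite{CCL}, which in turn follows Loi \cite{Loi}. There one supposes that $(w_f)$ fails and chooses a definable wing of bad points. The contradiction comes from a key lemma: a bounded definable function has generically bounded derivative, because by the Jacobian property it would otherwise stretch a ball too much. We apply this argument to bad configurations of $n+1$ points, using a scale-invariant form of the key lemma (Lemma \ref{key}); related gradient estimates are central in \cite{HY}. Two further ingredients are needed to keep track of the scale. Lemma \ref{selection} chooses a definable curve through bad configurations without shrinking the ball on which it is well behaved. Lemma \ref{pivot} shows that a ball avoiding all definable sets of dimension $<d$ provides $d$ independent directions in which to differentiate. Apart from dimension theory, only definable functions of one variable are used.

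\tableofcontents

\section{Preliminaries}

\subsection{Definable sets over valued fields}\label{setting}
All valuations are nontrivial and written multiplicatively, as $|\cdot|:K\to\Gamma\cup\{0\}$. We write $\cO$ for the valuation ring and $\cM$ for its maximal ideal. The space $K^n$ carries the maximum norm, and $B(x,r)=\{y\mid |y-x|<r\}$ for $r\in\Gamma$. If $M$ is an $\cO$-submodule of $K^n$ and $\beta=|t|$, we write $\beta M$ for $tM$.

Suppose that $K$ has characteristic zero. We write $\alpha\lesssim\beta$ if $|N|\alpha\le\beta$ for some integer $N\ge1$, and $\alpha\ll\beta$ if $\alpha<|N|\beta$ for all $N\geq 1$. Thus $\alpha\ll\beta$ is the negation of $\beta\lesssim\alpha$. In residue characteristic zero these relations are $\le$ and $<$. For $m\ge1$ let $\rv_m:K\to\RV_m=K/(1+m\cM)$ be the quotient map.

We fix a theory $\cT$ of valued fields of characteristic zero, not necessarily complete and possibly in a larger language. We assume that $\cT$ is $1$-h-minimal in the sense of \cite{CHR} and \cite{CHRV}. By those papers, examples include the theory of all henselian valued fields of characteristic zero, the theory of a finite extension of $\QQ_p$ with its semi-algebraic or subanalytic structure, and more generally henselian fields of characteristic zero with analytic structure. The property is preserved by adding constants.

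A \emph{definable set} is given by a formula without parameters. It is read in all models of $\cT$, and we attribute a property to it when the property holds in every model. Inside a model $K$, and for $A\subset K$, we also use $A$-definable sets. We call a set \emph{$A^+$-definable} if it can be defined with parameters from $A$ and from the sorts $\RV_m$. Parameters from $\Gamma$ are then allowed too. We write $\acl(A)\subset K$ for the union of the finite $A$-definable subsets of $K$, and $Ab$ for $A\cup\{b\}$.

\subsection{Preparation and the Jacobian property}
Let $E\subset K$ be finite and nonempty. A ball \emph{$m$-next to $E$} is a set
\[
B(t,|m||t-c|)=\{t'\mid \rv_m(t'-c)=\rv_m(t-c)\},
\]
where $t\notin E$ and $c$ is a point of $E$ nearest to $t$. A \emph{submanifold} of dimension $j$ of $K^n$ is a set which, near each of its points, is the graph of a $C^1$ map defined on an open subset of a coordinate space $K^j$. We use Hensel minimality only through the following results.

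\begin{theorem}[\cite{CHR}, \cite{CHRV}]
Let $K$ be a model of $\cT$ and $A\subset K$.
\begin{enumerate}
\item[(H1)] For every $A^+$-definable $\Sigma\subset K$ there are a finite nonempty $A$-definable set $E$ and an integer $m\geq 1$ such that each ball $m$-next to $E$ is contained in $\Sigma$ or disjoint from it.
\item[(H2)] For every $A^+$-definable $g:K\to K$ there are $E$ and $m$ as above such that, on each ball $m$-next to $E$, the function $g$ is differentiable, $|g'|$ is constant, and $|g(t)-g(t')|=|g'(t)||t-t'|$.
\item[(H3)] The operator $\acl$ has the exchange property. Let $\dim Z$ be the largest $j$ such that some coordinate projection of $Z$ to $K^j$ has nonempty interior. Then the rank of a tuple with respect to $\acl$ is the least dimension of a definable set containing it. For sets defined with parameters, dimension zero means finite and nonempty, definable maps do not raise dimension, and $\dim(\overline Z\setminus Z)<\dim Z$ if $Z\neq\emptyset$. Definable functions are $C^1$ outside a set of smaller dimension.
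\end{enumerate}
\end{theorem}

Property (H2) is the Jacobian property. We also need a standard consequence of (H3). If $\dim Z\le j$, let $\Reg_jZ$ be the set of points of $Z$ near which $Z$ is a submanifold of dimension $j$. It is open in $Z$, it is definable over the same parameters as $Z$ together with its tangent spaces, and its complement in $Z$ has dimension $<j$. In particular a set defined with parameters has only finitely many isolated points.

The next lemma is also standard (see \cite{CHR}), and we recall its proof.

\begin{lem}\label{branch}
If $z\in\acl(Ab)$, then $z=g(b)$ for some $A^+$-definable $g:K\to K$.
\end{lem}
\begin{proof}
Choose an $A$-definable family $(E_t)_{t\in K}$ of sets with at most $k$ elements such that $z\in E_b$, and put $m=k!$. Given $c\in E_t$, define $E^0=E_t$ and
\[
E^{l+1}=\{c'\in E^l\mid \rv_m(c'-\mu_l)=\rv_m(c-\mu_l)\},
\]
where $\mu_l$ is the mean of $E^l$. If $E^l$ has $e\ge2$ elements, then $E^{l+1}\ne E^l$. Indeed, otherwise all the $c'-\mu_l$ would lie in $u(1+m\cM)$ for some $u\ne0$, and their sum would have norm $|eu|$ instead of $0$. Hence $E^k=\{c\}$, and the tuple $\iota_t(c)=(\rv_m(c-\mu_l))_{l<k}$ determines $c$ within $E_t$. Let $g(t)$ be the element $c$ of $E_t$ with $\iota_t(c)=\iota_b(z)$ if there is one, and $0$ otherwise.
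\end{proof}

\subsection{Linear algebra}
Here $K$ is any valued field. A family of vectors is \emph{orthonormal} if it lies in $\cO^n$ and is linearly independent modulo $\cM$. One then has $|\sum c_iv_i|=\max|c_i|$, and the family remains orthonormal under perturbations of norm $<1$. Every subspace $V$ has an orthonormal basis. There is also a set $I$ of $\dim V$ coordinates such that the projection to $K^I$ is isometric on $V$: choose a Pl\"ucker coordinate of maximal norm. Whether $I$ has this property depends only on the reduction of $V$ modulo $\cM$.

For subspaces $V$ and $W$, let $\delta(V,W)$ be the least $\varepsilon$ such that
\[
V\cap\cO^n\subset W+\varepsilon\cO^n .
\]
It is enough to test this inclusion on an orthonormal basis of $V$. We always have $\delta(V,W)\le1$, and $\delta(V,W)=0$ means that $V\subset W$.

The following Helly type statement can be found in the work of Chernikov and Mennen \cite{CM}.

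\begin{lem}\label{helly}
The intersection of finitely many $\cO$-submodules of $K^n$ equals the intersection of at most $n$ of them.
\end{lem}
\begin{proof}
Suppose that $M_1\cap\dots\cap M_s$ is irredundant and $s>n$. Choose $v_i\notin M_i$ lying in all the other $M_j$. Dividing a nontrivial linear relation among the $v_i$ by a coefficient of maximal norm, we write some $v_i$ as an $\cO$-linear combination of the others. These all lie in $M_i$, a contradiction.
\end{proof}

\section{Lipschitz stratifications}

\subsection{Definition}
Let $K$ be any valued field. Following Mostowski, we describe stratifications by their skeleta. A \emph{stratification} of a closed set $X\subset K^n$ is a sequence of closed sets
\[
\emptyset=S_{-1}\subset S_0\subset\dots\subset S_n=X
\]
such that each \emph{stratum} $S_j\setminus S_{j-1}$ is empty or a submanifold of dimension $j$. It is \emph{compatible} with a set $X'$ if $X'$ meets each stratum in a relatively open and closed subset. For $y\in X$ we write $T_y$ for the tangent space at $y$ to the stratum of $y$.

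\begin{definition}\label{defL}
Let $C\in\Gamma$, $C\ge1$. The stratification is \emph{Lipschitz with constant $C$} if the following holds. Let $1\le d\le n$, $x\in X$ and $r\in\Gamma$ be such that $B(x,r)\cap S_{d-1}=\emptyset$, and let $Y\subset X$ be finite. Then there is a subspace $V\subset K^n$ of dimension $d$ such that
\begin{equation}\tag{$L$}\label{L}
\delta(V,T_y)\le C\,\frac{|x-y|}{r}\qquad\text{for all }y\in Y.
\end{equation}
\end{definition}

\begin{remark}\label{remL}
(i) Points $y$ outside $B(x,r)$ impose no condition.

(ii) A subspace $V$ as in (\ref{L}) exists if and only if the intersection of the modules $T_y+(C|x-y|/r)\cO^n$, $y\in Y$, contains an orthonormal family of $d$ vectors. By Lemma \ref{helly} it is therefore enough to consider sets $Y$ with at most $n$ elements. In particular, for definable stratifications the condition is of first order.

(iii) If $K$ is locally compact, one may take $Y=X$, since the Grassmannian is compact.

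(iv) If $x\in Y$, then $V\subset T_x$. When $x$ lies on the stratum of dimension $d$ this forces $V=T_x$, so a Lipschitz stratification satisfies Verdier's condition $(w)$.
\end{remark}

\subsection{Condition $(w)$ is not enough}\label{example}
The following example, of a kind familiar in the archimedean theory, shows what has to be added to the stratifications of \cite{CCL}. Let $K$ be a $p$-adic field, let $\varepsilon\in K$ be a nonsquare, and put $g(t,u)=u^2(u^2-\varepsilon t^2)$. Let $X\subset K^3$ be the union of the plane $K^2\times\{0\}$ and the graph of $g$. These two sheets meet only along the first axis $Ke_1$, which we take as $S_1$. We take $S_0=\{e_1\}$ and $S_2=X$. At the point $y$ of the graph above $(t,u)$, $u\neq 0$, we have $\delta(Ke_1,T_y)\le|\partial g/\partial t|=|2\varepsilon tu^2|$, while the distance from $y$ to the axis is at least $|u|$. So $(w)$ holds along the axis.

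Now let $s\neq 0$ tend to $0$, and take $x=(s,s,0)$, $d=1$ and $r=1$. Condition (\ref{L}) at $y=x$ and $y=(s,0,0)$ forces $V$ to be spanned by a vector $(1,\alpha,0)$ with $|\alpha|\le C|s|$. At $y=(s,s,g(s,s))$ it then gives
\[
|-2\varepsilon s^3+\alpha(4-2\varepsilon)s^3|\le C\,|1-\varepsilon|\,|s|^4,
\]
which is false for small $s$. The stratification is therefore not Lipschitz. The failure is caused by the varying distance between the two sheets, and it is seen only by comparing three points.

\subsection{Chains}
For $C=1$, the conclusion of the next proposition is the flag form of the valuative Mostowski conditions of \cite{HY} and \cite{CKH}.

\begin{prop}\label{chains}
Let $(S_j)$ be Lipschitz with constant $C$. Let $a_0,\dots,a_m$ be points on strata of dimensions $e_0\ge\dots\ge e_m$, and let $\lambda_1,\dots,\lambda_{m+1}\in\Gamma$. Assume that $|a_0-a_k|\le\lambda_k$ and $C\lambda_k<\lambda_{k+1}$ for $1\le k\le m$, and that $B(a_0,\lambda_{k+1})\cap S_{e_k-1}=\emptyset$ for $0\le k\le m$. Then there are subspaces $V_{k,l}$ of dimension $e_l$, for $0\le k\le l\le m$, such that
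\[
V_{k,m}\subset\dots\subset V_{k,k}=T_{a_k},
\qquad
\delta(V_{k,l},V_{k+1,l})\le C\,\frac{\lambda_{k+1}}{\lambda_{l+1}}\quad\text{for }k<l.
\]
\end{prop}
\begin{proof}
Let $V^l$ be given by (\ref{L}) for $x=a_0$, $d=e_l$, $r=\lambda_{l+1}$ and $Y=\{a_0,\dots,a_m\}$, with $V^l=0$ if $e_l=0$. Put $e_{m+1}=0$. Since the reduction of $V^l$ has dimension $e_l$, we can choose successively an orthonormal family $v_1,\dots,v_{e_0}$ with $v_i\in V^l$ for $e_{l+1}<i\le e_l$. For such an $i$ put $v_i^0=v_i\in T_{a_0}$, and for $1\le k\le l$ choose $v_i^k\in T_{a_k}$ with
\[
|v_i^k-v_i|\le C\lambda_k/\lambda_{l+1}<1.
\]
As the $\lambda_l$ increase, this inequality holds for all $i\le e_l$. The vectors $v_i^k$, $i\le e_l$, are therefore orthonormal. Let $V_{k,l}$ be their span. For $k<l$ and $i\le e_l$ we have $|v_i^k-v_i^{k+1}|\le C\lambda_{k+1}/\lambda_{l+1}$, which gives the estimate. The inclusions are clear, and $V_{k,k}=T_{a_k}$ by dimension.
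\end{proof}

\subsection{Existence theorems}
The following three results are proved in section \ref{proof}.

\begin{theorem}\label{main}
Let $\cT$ be a $1$-h-minimal theory of valued fields of characteristic zero, and let $X_1,\dots,X_s$ be definable subsets of $K^n$. There are an integer $N\ge1$ and a definable stratification of $K^n$, compatible with the $X_i$ and with $S_0\ne\emptyset$, which is Lipschitz with constant $1/|N|$ in every model of $\cT$.
\end{theorem}

In residue characteristic zero the constant is $1$. Since $\cT$ need not be complete, one may add constants for the parameters of a definable family of sets. The theorem then gives a definable family of stratifications with a common constant.

\begin{theorem}\label{padic}
Let $K$ be a finite extension of $\QQ_p$, and let $X\subset K^n$ be a nonempty closed semi-algebraic, resp.\ subanalytic, set. Then $X$ has a semi-algebraic, resp.\ subanalytic, Lipschitz stratification with analytic strata and $S_0\ne\emptyset$. In particular there is $C'$ with the following property: if $S_{j-1}\subset W\subset S_j$, every $L$-Lipschitz vector field on $W$ tangent to the strata extends to a $C'L$-Lipschitz vector field on $X$ tangent to the strata.
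\end{theorem}

\begin{theorem}\label{algebraic}
Let $k$ be a field of characteristic zero and let $X_1,\dots,X_s$ be closed subvarieties of $\AA^n_k$. There are an integer $N\ge1$ and closed subvarieties $S_0\subset\dots\subset S_n=\AA^n_k$, with $S_j\setminus S_{j-1}$ empty or smooth of pure dimension $j$, such that for every henselian valued field $K\supset k$ the sets $S_j(K)$ form a Lipschitz stratification with constant $1/|N|$, compatible with the $X_i(K)$.

If $k=\QQ$, one can choose $N$ and models of the $S_j$ over $\ZZ[1/N]$ so that the stratification is also Lipschitz, with constant $1$, over every henselian valued field of positive characteristic prime to $N$.
\end{theorem}

\section{Derivatives at free points}

In this section $K$ is a model of $\cT$.

\subsection{Differentiating algebraic elements}\label{derivative}
Let $A\subset K$ and $b\notin\acl(A)$. Given $z\in\acl(Ab)$, write $z=g(b)$ as in Lemma \ref{branch} and put
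\[
\partial z=g'(b).
\]
The derivative exists by (H2). It does not depend on $g$, because by (H1) two $A^+$-definable functions that agree at $b$ agree on a ball around $b$. The map $\partial$ is additive, and it does not change when $A$ is enlarged, as long as $b$ stays outside $\acl(A)$. We have $\partial b=1$ and $\partial=0$ on $\acl(A)$. We apply $\partial$ to tuples coordinatewise.

If $z\in\acl(Ab)^n$ lies on an $A$-definable submanifold $\Sigma$, then
\begin{equation}\label{tangent}
\partial z\in T_z\Sigma .
\end{equation}
Indeed, writing $z=g(b)$, we have $g(t)\in\Sigma$ for all $t$ near $b$ by (H1).

\begin{definition}
Let $r\in\Gamma$. We say that $b$ is \emph{$r$-free over $A$} if $r\lesssim|b-c|$ for all $c\in\acl(A)$.
\end{definition}

If $b$ is $r$-free over $A$, every ball $m$-next to a finite $A$-definable set and containing $b$ has radius $\gtrsim r$. So (H1) gives, for each $A^+$-definable $\Sigma\subset K$,
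\begin{equation}\label{same}
|b-b'|\ll r\quad\Longrightarrow\quad(b\in\Sigma\iff b'\in\Sigma).
\end{equation}

\subsection{The key lemma and its converse}
The first lemma is the scale-invariant form of the key lemma of \cite[section 4]{CCL}.

\begin{lem}\label{key}
If $b$ is $r$-free over $A$, then $|\partial z|\lesssim|z|/r$ for all $z\in\acl(Ab)$.
\end{lem}
\begin{proof}
Write $z=g(b)$. By (H1) and (H2) there is a ball $B(b,R)$, with $r\lesssim R$, on which $g$ has the Jacobian property and $\rv_1(g(t))=\rv_1(z)$. If $z=0$, then $g$ vanishes on this ball. Otherwise we have
\[
|\partial z|\,|t-b|=|g(t)-z|<|z|\qquad\text{for }|t-b|<R.
\]
If $|\partial z|>|z|/R$, a point $t$ with $|t-b|=|z|/|\partial z|$ contradicts this. Hence $|\partial z|\le|z|/R$.
\end{proof}

\begin{lem}\label{converse}
Let $A=\acl(A)$ and $b\notin A$. Let $z\in\acl(Ab)$ satisfy $|\partial z|\le1$. Then for every $c\in A$ there is $c'\in A$ with $|z-c'|\lesssim|b-c|$.
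\end{lem}
\begin{proof}
We may assume that $z\notin A$. Write $z=g(b)$, take $E$ and $m$ as in (H2), and add $c$ to $E$. Let $B$ be the ball $m$-next to $E$ that contains $b$. It is $A^+$-definable, and for $t\in B$ we have $|g(t)-z|\le|t-b|<|b-c|$. So $g(B)$ is an $A^+$-definable subset of $B(z,|b-c|)$ containing $z$. By (H1) it contains a ball $B(z,|m'||z-c'|)$ with $c'\in A$. It follows that $|m'||z-c'|\le|b-c|$.
\end{proof}

\subsection{Selection without loss of scale}
The next lemma takes the place of the choice of a wing. It does not require definable Skolem functions.

\begin{lem}\label{selection}
Let $b$ be $r$-free over $A$, and let $P\subset K^k$ be nonempty and $\acl(Ab)^+$-definable. Then there is $A'\supset A$ such that $b$ is $r$-free over $A'$ and $P$ has a point with coordinates in $\acl(A'b)$.
\end{lem}
\begin{proof}
It is enough to treat $k=1$. In general one applies this case to the first projection of $P$, passes to the fibre over the point obtained, and continues.

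We may assume that $P$ does not meet $\acl(Ab)$. By (H1), applied over $\acl(Ab)$, the set $P$ contains $c+U$, where $c\in\acl(Ab)$ and $U=\rv_m^{-1}(\xi)$ for some $m$ and some $\xi\in\RV_m$. By our assumption
\begin{equation}\label{miss}
U\cap\acl(Ab)=\emptyset.
\end{equation}
Choose any $u\in U$ and put $A'=Au$. Then $c+u$ lies in $P\cap\acl(A'b)$.

Suppose that $b$ is not $r$-free over $A'$, so that $|b-b'|\ll r$ for some $b'\in\acl(Au)$. Choose an $A$-definable family $(E_t)_{t\in K}$ of finite sets with $b'\in E_u$. The set $\bigcup_{t\in U}E_t$ is $A^+$-definable and contains $b'$. By (\ref{same}) it contains $b$. Thus $b\in\acl(At)\setminus\acl(A)$ for some $t\in U$. The exchange property gives $t\in\acl(Ab)$, contrary to (\ref{miss}).
\end{proof}

\section{Existence of Lipschitz stratifications}\label{proof}

The three existence theorems rest on the following statement, which produces one skeleton at a time.

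\subsection{A first reduction}

\begin{prop}\label{step}
Let $\Sigma\subset K^n$ be a finite disjoint union of definable submanifolds. For $y\in\Sigma$, let $T_y$ be the tangent space at $y$ to the submanifold containing $y$. Let $1\le d\le n$. Then there are a definable set $Z\subset K^n$ of dimension $<d$ and an integer $N\ge1$ such that the following holds in every model. If $B(x,r)\cap Z=\emptyset$ and $Y\subset\Sigma$ is finite, there is a subspace $V$ of dimension $d$ with
\[
\delta(V,T_y)\le\frac{|x-y|}{|N|\,r}\qquad\text{for all }y\in Y.
\]
\end{prop}

As in Remark \ref{remL} (ii), it is enough to consider sets $Y=\{y_1,\dots,y_n\}$. The requirement on $(Z,N)$ becomes weaker when $Z$ is enlarged or $N$ is replaced by a multiple. Suppose that no pair $(Z,N)$ satisfies it. By compactness we find an $\aleph_0$-saturated model $K$, with $x\in K^n$, $r\in\Gamma$ and $y_1,\dots,y_n\in\Sigma$, such that:
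\begin{enumerate}
\item[(a)] the ball $B(x,r)$ meets no definable set of dimension $<d$;
\item[(b)] no subspace $V$ of dimension $d$ satisfies $\delta(V,T_{y_j})\lesssim|x-y_j|/r$ for all $j$.
\end{enumerate}
Having dimension $<d$ is a first order property, so a formula defining such a set in $K$ can be modified to do so in all models. By (a) and (H3), every point of $B(x,r)$ therefore has rank at least $d$. We shall contradict (b).

\subsection{The choice of coordinates}
Among the points $a$ with $|a-x|\ll r$, choose one of least rank. Call this rank $e$, so that $e\ge d$. Let $M$ be a definable set of dimension $e$ containing $a$. The point $a$ lies in $\Reg_eM$, because it lies in no definable set of smaller dimension. Replacing $M$ by $\Reg_eM$, we may assume that $M$ is a submanifold. Choose a set $I$ of $e$ coordinates such that the projection $z\mapsto z_I$ is isometric on $T_aM$.

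By differentiability we have $|z_I-a_I|=|z-a|$ for $z\in M$ close to $a$. So $a$ is isolated in its fibre over $a_I$, and the coordinates of $a$ lie in $\acl(a_I)$. Since $a$ has rank $e$, the $a_i$ with $i\in I$ are independent.

For $i\in I$ put $A_i=\acl(\{a_l\mid l\in I,\ l\ne i\})$, and let $w_i$ be the vector of $T_aM$ whose projection to $K^I$ is the basis vector of index $i$. The family $(w_i)_{i\in I}$ is orthonormal, and each $w_i$ is definable from $a$.

\begin{lem}\label{pivot}
For each $i\in I$, the element $a_i$ is $r$-free over $A_i$, and the derivative of \ref{derivative} attached to $(A_i,a_i)$ satisfies $\partial a=w_i$.
\end{lem}
\begin{proof}
By (\ref{tangent}) the vector $\partial a$ lies in $T_aM$, and it has the same projection to $K^I$ as $w_i$. Hence $\partial a=w_i$, and in particular $|\partial a_l|\le1$ for all $1\le l\le n$.

Suppose that $|a_i-c|\ll r$ for some $c\in A_i$. By Lemma \ref{converse} there is, for each $l$, an element $c_l\in A_i$ with $|a_l-c_l|\lesssim|a_i-c|$. The point $a'=(c_1,\dots,c_n)$ satisfies $|a'-x|\ll r$ and has rank at most $e-1$. This contradicts the choice of $a$.
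\end{proof}

\subsection{End of the proof of Proposition \ref{step}}
Fix $i\in I$, and write $A=A_i$, $b=a_i$ and $w=w_i$. For $\mu\in\Gamma$, call a tuple $(\tilde x,\tilde y_1,\dots,\tilde y_n)\in K^n\times\Sigma^n$ \emph{$\mu$-good} if there is $v\in K^n$ such that
\begin{equation}\label{good}
|v-w|\le\mu\,|\tilde x-a|,\qquad
v\in T_{\tilde y_j}+\mu\,|\tilde x-\tilde y_j|\,\cO^n\quad(1\le j\le n).
\end{equation}
A $\mu$-good tuple is $\mu'$-good for every $\mu'\ge\mu$.

We claim that $(x,y_1,\dots,y_n)$ is $\mu$-good for some $\mu\lesssim1/r$. If not, saturation provides $\mu$ such that $\mu\ge1/(|N|r)$ for all $N$ and the tuple is not $\mu$-good. The set $P$ of tuples in $K^n\times\Sigma^n$ that are not $\mu$-good is then nonempty. It is defined from $a$ and $\mu$, so it is $\acl(Ab)^+$-definable. By Lemmas \ref{pivot} and \ref{selection} there are a set $A'\supset A$, over which $b$ is $r$-free, and a tuple $(\tilde x,\tilde y_1,\dots,\tilde y_n)\in P$ with coordinates in $\acl(A'b)$.

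Let $\partial$ be the derivative attached to $(A',b)$, and put $v=\partial\tilde x$. We have $\partial a=w$, and $\partial\tilde y_j\in T_{\tilde y_j}$ by (\ref{tangent}). Lemma \ref{key}, applied to the coordinates of $\tilde x-a$ and of the $\tilde x-\tilde y_j$, gives
\[
|v-w|\lesssim\frac{|\tilde x-a|}{r},\qquad
|v-\partial\tilde y_j|\lesssim\frac{|\tilde x-\tilde y_j|}{r}.
\]
So (\ref{good}) holds with $1/(|N|r)$ in place of $\mu$ for some $N$, and hence with $\mu$ itself. This contradicts the definition of $P$ and proves the claim.

We thus obtain, for each $i\in I$, a vector $v_i$ with $|v_i-w_i|\lesssim|x-a|/r$ whose distance to each $T_{y_j}$ is $\lesssim|x-y_j|/r$. As $|x-a|\ll r$, we have $|v_i-w_i|<1$, so the family $(v_i)_{i\in I}$ is orthonormal. The span $V$ of any $d$ of these vectors satisfies $\delta(V,T_{y_j})\lesssim|x-y_j|/r$ for all $j$, contrary to (b). \qed

\subsection{Proof of Theorem \ref{main}}\label{assemble}
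We construct closed definable sets $Z_n,\dots,Z_0$ with $\dim Z_j\le j$, starting from $Z_n=K^n$. Let $d\ge1$ and suppose that $Z_n,\dots,Z_d$ have been chosen. For $j\ge d$ put
\[
\Sigma^d_j=\Reg_jZ_j\setminus\bigcup_{d\le l<j}Z_l.
\]
These are disjoint submanifolds. Proposition \ref{step}, applied to their union, gives a set $Z$ and an integer $N_d$. Let $Z_{d-1}$ be the closure of the union of the following sets:
\begin{itemize}
\item the set $Z$;
\item the set $Z_d\setminus\Reg_dZ_d$;
\item the boundaries in $Z_d$ of the sets $X_i\cap Z_d$;
\item the origin.
\end{itemize}
By (H3) it has dimension $<d$.

Put $S_j=Z_0\cup\dots\cup Z_j$ and $N=N_1\cdots N_n$. The set $S_0$ is finite and nonempty. For $j\ge1$, the set $S_j\setminus S_{j-1}$ is open in $\Reg_jZ_j$ and avoids the boundaries of the $X_i\cap Z_j$ in $Z_j$. So $(S_j)$ is a stratification compatible with the $X_i$.

Suppose that $B(x,r)\cap S_{d-1}=\emptyset$. Then $B(x,r)$ avoids the set $Z$ chosen at step $d$. Each point of $B(x,r)$ lies on a stratum of some dimension $j\ge d$. This stratum is open in $\Sigma_j^d$, so the two have the same tangent spaces. By Proposition \ref{step} and Remark \ref{remL} (i), condition (\ref{L}) holds with $C=1/|N|$. \qed

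\subsection{Proof of Theorem \ref{padic}}
Let $\cT$ be the theory of $K$ in the semi-algebraic or subanalytic language, with constants for the elements of $K$. It has definable Skolem functions \cite{vdD84,DvdD}. So there is a definable map $\nu:K^n\to X$ sending each point to a nearest point of $X$.

We repeat the construction of \ref{assemble}, starting from $Z_n=X$, with three changes. We replace the origin by a point of $X$. We add to $Z_{d-1}$ a definable subset of $Z_d$ of dimension $<d$ outside which $Z_d$ is an analytic manifold \cite{DvdD}. Finally we replace $Z$ by $\nu(Z)$, which also has dimension $<d$. All the $Z_j$ now lie in $X$. If $x\in X$ and $z\in Z\cap B(x,r)$, then $|\nu(z)-z|\le|x-z|<r$, so that $\nu(z)\in B(x,r)$. Hence a ball centred on $X$ that avoids $\nu(Z)$ also avoids $Z$, and (\ref{L}) follows as before. The extension property is given by Theorem \ref{extension} below. \qed

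\subsection{Proof of Theorem \ref{algebraic}}
Let $\cT$ be the theory of henselian valued fields containing $k$, with constants for the elements of $k$. In its models the rank of a tuple is its transcendence degree over $k$ \cite{vdD89}. Condition (a) was used only to bound ranks from below. The proof of Proposition \ref{step} therefore shows that $Z$ can be taken to be a closed subvariety of $\AA^n_k$ of dimension $<d$.

We now carry out \ref{assemble} with reduced subvarieties and Zariski closures. We replace $\Reg_jZ_j$ by the locus where $Z_j$ is smooth of dimension $j$. Its points over a henselian field form a submanifold whose tangent spaces are the Zariski tangent spaces. We replace the boundary of $X_i\cap Z_d$ by the intersection of $X_i$ with the components of $Z_d$ not contained in $X_i$. This proves the first assertion.

Let $k=\QQ$, and enlarge $N$ so that the $S_j$ have models over $\ZZ[1/N]$ with smooth strata. By Remark \ref{remL} (ii), being Lipschitz with constant $1$ is expressed by one sentence. If it failed in henselian fields of arbitrarily large positive characteristic, it would fail in an ultraproduct of them, which is henselian of residue characteristic zero. This is impossible by the first assertion. So it suffices to multiply $N$ by finitely many primes. \qed

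\section{Extension of Lipschitz vector fields}

In this section $K$ is a non-archimedean local field of any characteristic, with $q$ elements in its residue field and $\Gamma=q^{\ZZ}$. No definability is assumed. We fix a stratification $(S_j)$ of a closed set $X\subset K^n$ with $S_0\ne\emptyset$, and we put
\[
\rho_d(x)=\dist(x,S_{d-1})\qquad(1\le d\le n+1).
\]
These distances are attained. A vector field $w:W\to K^n$ on $W\subset X$ is \emph{stratified} if $w(y)\in T_y$ for all $y\in W$.

\subsection{The extension theorem}
The following is the non-archimedean counterpart of Parusi\'nski's characterization \cite{Par88}.

\begin{theorem}\label{extension}
The following conditions are equivalent.
\begin{enumerate}
\item[(i)] The stratification is Lipschitz with some constant $C$.
\item[(ii)] There is $C'$ such that, whenever $S_{j-1}\subset W\subset S_j$, every stratified $L$-Lipschitz vector field on $W$ extends to a stratified $C'L$-Lipschitz vector field on $X$.
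\end{enumerate}
If \textup{(i)} holds, one may take $C'=C^{n(3n+1)}$. In particular, if $C=1$ the Lipschitz constant is preserved.
\end{theorem}

\subsection{Modules of admissible values}
Let $M$ be a bounded $\cO$-submodule of $K^n$. By the theory of elementary divisors there are an orthonormal basis $e_1,\dots,e_n$ and numbers $\sigma_1(M)\ge\dots\ge\sigma_n(M)\ge0$ such that
\[
M=\Bigl\{\sum c_de_d\ \Big|\ |c_d|\le\sigma_d(M)\Bigr\}.
\]
We use three properties of these numbers.
\begin{enumerate}
\item[(1)] If $M\supset V\cap s\cO^n$ with $\dim V=d$, then $\sigma_d(M)\ge s$. Indeed, $V$ meets the span of $e_d,\dots,e_n$ nontrivially.
\item[(2)] If $M\subset U+s\cO^n$ with $\dim U<d$, then $\sigma_d(M)\le s$. Indeed, one of $e_1,\dots,e_d$ is at distance $1$ from $U$.
\item[(3)] If $M\subset M'$ and $\sigma_d(M')\le C\sigma_d(M)$ for all $d$, then $M'\subset C^nM$. Indeed, the two modules have the same span, and the index of $M$ in $M'$ is at most $C^n$.
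\end{enumerate}

Assume that the stratification is Lipschitz with constant $C$, and put $C_1=C^n$. For $x\in X$ let
\[
D(x)=\bigcap_{y\in X}\bigl(T_y+|x-y|\,\cO^n\bigr).
\]
This is a submodule of $T_x$, and it is bounded because $S_0\ne\emptyset$. It contains the value at $x$ of every stratified $1$-Lipschitz vector field on $X$. Refinements of this kind are a standard device in Lipschitz selection problems; see \cite{FS}.

\begin{lem}\label{modules}
Let $x$ lie on the stratum of dimension $j$.
\begin{enumerate}
\item[(a)] We have $\sigma_d(D(x))\ge\rho_d(x)/C$ for $1\le d\le n$. If $j\ge1$, then $D(x)$ contains $T_x\cap(\rho_j(x)/C)\cO^n$.
\item[(b)] If $v\in T_x$ and $v\in T_y+|x-y|\cO^n$ for all $y\in S_{j-1}$, then $v\in C_1D(x)$.
\item[(c)] For all $x'\in X$ we have $D(x')\subset C_1\bigl(D(x)+|x-x'|\cO^n\bigr)$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) If $\rho_d(x)>0$, apply (\ref{L}) with $r=\rho_d(x)$ and $Y=X$, as Remark \ref{remL} (iii) allows. We obtain a subspace $V$ of dimension $d$ with $V\cap(\rho_d(x)/C)\cO^n\subset D(x)$, and we conclude by (1). For $d=j$ we have $V=T_x$.

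(b) The vectors $v$ in question form a bounded module $M'\supset D(x)$. For $d\le j$, take for $y$ a point of $S_{d-1}$ nearest to $x$. Then (2) gives $\sigma_d(M')\le\rho_d(x)$. For $d>j$ we have $\sigma_d(M')=0$. Now apply (a) and (3).

(c) Put $r=|x-x'|$, $M=D(x)+r\cO^n$ and
\[
M'=\bigcap_{y\in X}\bigl(T_y+\max(r,|x-y|)\,\cO^n\bigr).
\]
Then $M'$ contains $M$, and by the ultrametric inequality it contains $D(x')$. As in (b) we find $\sigma_d(M')\le\max(r,\rho_d(x))$. On the other hand $\sigma_d(M)=\max(r,\sigma_d(D(x)))$ is at least $\max(r,\rho_d(x))/C$. Now apply (3).
\end{proof}

\subsection{Proof of Theorem \ref{extension}}
Assume (i). It suffices to extend a stratified $1$-Lipschitz field $w$ from $W$ to $S_j$ with constant $C^{3n+1}$, since we can rescale and repeat this at most $n$ times. A stratified field vanishes on $S_0$, so we may assume that $j\ge1$. By continuity of $w$ and of the tangent spaces along a stratum, we may also assume that $W$ is closed. Lemma \ref{modules} (b) gives $w(x)\in C_1D(x)$ for all $x\in W$.

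The balls $B(y,\dist(y,W)/C)$, for $y\in S_j\setminus W$, are disjoint from $W$, and any two of them are equal or disjoint. Let $B$ be one of them. Choose $y_B\in B\cap S_j$, put $s_B=\dist(y_B,W)$, and choose $x_B\in W$ with $|x_B-y_B|=s_B$. Note that $s_B\le\rho_j(y_B)$, and that $\rho_j$ and the distance to $W$ are constant on $B$. By Lemma \ref{modules} (c) there is
\[
u\in C_1^2D(y_B)\qquad\text{with}\qquad|u-w(x_B)|\le C_1^2s_B.
\]
For $y\in B\cap S_j$, condition (\ref{L}) gives $\delta(T_{y_B},T_y)<1$. These tangent spaces thus have the same reduction, and one coordinate projection $\pi:K^n\to K^j$ is isometric on all of them. We define $w(y)$ as the vector of $T_y$ with $\pi(w(y))=\pi(u)$. In particular $w(y_B)=u$.

Let us check that $w(y)\in C_1^3D(y)$. By Lemma \ref{modules} (c) there is $u'\in C_1^3D(y)$ with $|u-u'|\le C_1^3|y-y_B|$. The vector $w(y)-u'$ lies in $T_y$, so its norm is
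\[
|\pi(u-u')|\le C_1^3|y-y_B|\le C_1^3\rho_j(y)/C.
\]
By Lemma \ref{modules} (a) it lies in $C_1^3D(y)$, and so does $w(y)$.

Now let $y,y'\in B\cap S_j$. By the definition of $D(y)$ there is $u''\in T_{y'}$ with $|w(y)-u''|\le C_1^3|y-y'|$. We have $|w(y')-u''|=|\pi(w(y)-u'')|$, and therefore
\[
|w(y)-w(y')|\le C_1^3|y-y'|.
\]
In particular $|w(y)-w(x_B)|\le C_1^3s_B$ on $B\cap S_j$.

Two kinds of pairs remain. If $y\in B\cap S_j$ and $x\in W$, both $s_B$ and $|x-x_B|$ are at most $|x-y|$, so that $|w(y)-w(x)|\le C_1^3|x-y|$. If $y$ and $y'$ are points of $S_j$ in distinct balls $B$ and $B'$, then $s_B$ and $s_{B'}$ are at most $C|y-y'|$, and so is $|x_B-x_{B'}|$. Hence $|w(y)-w(y')|\le CC_1^3|y-y'|$. This proves (ii).

Conversely assume (ii), with $C'\ge1$ in $\Gamma$, and put $\varepsilon=1/(qC')$. Let $x\in X$ and suppose that $B(x,r)\cap S_{d-1}=\emptyset$. Since $\rho_{n+1}(x)=0$, there is a least $j\ge d$ with $\rho_{j+1}(x)\le\varepsilon\rho_j(x)$. The number $\rho=\rho_j(x)$ is at least $\varepsilon^nr$. Choose $x'\in S_j$ with $|x-x'|\le\varepsilon\rho$. Then $\dist(x',S_{j-1})=\rho$, so $T_{x'}$ has dimension $j$ and contains an orthonormal family $e_1,\dots,e_d$.

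The vector field equal to $0$ on $S_{j-1}$ and to $e_i$ at $x'$ is stratified and $(1/\rho)$-Lipschitz. Let $w_i$ be an extension given by (ii). We have $|w_i(x)-e_i|\le C'\varepsilon<1$, so the $w_i(x)$ are orthonormal. Their span $V$ satisfies
\[
\delta(V,T_y)\le\max_i|w_i(x)-w_i(y)|\le C'\varepsilon^{-n}\,\frac{|x-y|}{r}
\]
for all $y\in X$. This proves (i). \qed

\end{document}
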